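\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bmm}{\mathbf{m}}

\title[Sets with few sums]{The divisor bound and optimal energy estimates for sets with few sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the classical divisor bound holds in every set of complex numbers with few sums. If $|A+A|\le K|A|$, then a non-zero number has at most $(2K)^{C(s,\epsilon)}|A|^{\epsilon}$ representations as a product of $s$ elements of $A$. We obtain this in a form which is sharp for all sizes of $K$. It follows that when $0\notin A$,
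\[ |\{(a_1,\dots,a_{2s})\in A^{2s} : a_1\cdots a_s=a_{s+1}\cdots a_{2s}\}|\le (2K)^{C(s,\epsilon)}|A|^{s+\epsilon}. \]
This settles the few-sums case of the Erd\H{o}s--Szemer\'edi conjecture for every number of factors, with polynomial dependence on $K$. We deduce a low-energy decomposition of arbitrary sets of complex numbers whose multiplicative part has the optimal exponent. The same method gives optimal bounds for the additive energies of the set of reciprocals of $A$.
\end{abstract}

\maketitle

\section{Introduction}

The sum--product phenomenon is the principle that a finite set of numbers cannot be highly structured under both addition and multiplication. For $s\in\NN$ and a finite set $A\subseteq\CC$, put
\[ sA=\{a_1+\dots+a_s : a_i\in A\}\quad\text{and}\quad A^{(s)}=\{a_1\cdots a_s : a_i\in A\}. \]
The central problem of the subject is due to Erd\H{o}s and Szemer\'edi \cite{ES}.

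\begin{conjecture}\label{es}
For all $s\ge2$ and $\epsilon>0$, every finite set $A\subseteq\ZZ$ satisfies
\[ \max\{|sA|,|A^{(s)}|\}\gg_{s,\epsilon}|A|^{s-\epsilon}. \]
\end{conjecture}

Lower bounds for these sets often come from upper bounds for energies. Let $E_s(A)$ and $M_s(A)$ count the solutions in $A$ of
\[ a_1+\dots+a_s=a_{s+1}+\dots+a_{2s}\quad\text{and}\quad a_1\cdots a_s=a_{s+1}\cdots a_{2s} \]
respectively. Both are at least $|A|^s$, and Cauchy's inequality gives $|A^{(s)}|\ge|A|^{2s}/M_s(A)$.

Conjecture \ref{es} has two extreme cases, in which $A$ has either few products or few sums. The first was settled by Bourgain and Chang \cite{BC}, who showed that $E_s(A)\ll K^{C}|A|^{s+\epsilon}$, with $C=C(s,\epsilon)$, when $A\subseteq\ZZ$ and $|A^{(2)}|\le K|A|$. Their result was sharpened in \cite{PZ}. The resulting sumset estimate now holds over $\CC$, by work of Mudgal \cite{Mu3} and of Gowers, Green, Manners and Tao \cite{GGMT}.

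This paper concerns the second case, in which $|A+A|\le K|A|$. For $s=2$ and real $A$ it was settled by Elekes and Ruzsa \cite{ER}, and Solymosi \cite{So} later proved that $M_2(A)\ll K^2|A|^2\log|A|$. For general $s$, Chang \cite{Ch1} proved a divisor bound in generalised arithmetic progressions and combined it with Freiman's theorem. This gives $|A^{(s)}|\gg_{s,\epsilon,K}|A|^{s-\epsilon}$, but it says nothing when $K$ is a small power of $|A|$.

In that range the known exponents are far smaller. Roche-Newton and Shkredov \cite{RS} obtained $|A^{(3)}|\gg|A|^{2+c}$ for a small $c>0$. Results on higher convex functions, due to Hanson, Roche-Newton and Rudnev \cite{HRR}, to Bradshaw, Hanson and Rudnev \cite{BHR} and to Mudgal \cite{Mu1}, apply to the logarithm and give savings which grow with $s$. For sets of positive reals, the strongest of these energy estimates \cite{BHR} has the shape
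\begin{equation}\label{old}
 M_s(A)\ll_s K^{O_s(1)}|A|^{2s-\log_2 s+O(1)}.
\end{equation}

We obtain the full saving $s-\epsilon$. In fact we bound every value of the divisor function
\[ d_s(A;n)=|\{(a_1,\dots,a_s)\in A^s : a_1\cdots a_s=n\}|. \]

\begin{theorem}\label{main}
For each $s\ge2$ there is $C_s>0$ with the following property. Let $A\subseteq\CC$ be a finite, non-empty set with $|A+A|\le K|A|$, and put $\lambda=\log|A|/\log 2K$. Then for every $n\ne0$,
\[ d_s(A;n)\le|A|^{C_s/\log(2+\lambda)}. \]
\end{theorem}

For $A=\{1,\dots,N\}$ this is the classical bound $N^{O_s(1/\log\log N)}$. The theorem shows that the same bound holds for any set of $N$ complex numbers with $K\le\exp((\log N)^{0.99})$. It is sharp over $\RR$ for all sizes of $K$, apart from the value of $C_s$; see Proposition \ref{sharp}. Its main consequence is as follows.

\begin{corollary}\label{fsmp}
For all $s\ge2$ and $0<\epsilon\le1$ there is $C\le\exp(O_s(1/\epsilon))$ such that every finite set $A\subseteq\CC\setminus\{0\}$ with $|A+A|\le K|A|$ satisfies $\max_n d_s(A;n)\le(2K)^C|A|^\epsilon$. In particular,
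\[ M_s(A)\le(2K)^C|A|^{s+\epsilon}\quad\text{and}\quad|A^{(s)}|\ge(2K)^{-C}|A|^{s-\epsilon}. \]
\end{corollary}

Thus $|A+A|\le|A|^{1+o(1)}$ forces $|A^{(s)}|\ge|A|^{s-o(1)}$ for every $s$. To our knowledge this is new for each $s\ge3$, even for integers. It holds over $\CC$ although Conjecture \ref{es} itself is false over $\RR$, as Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} recently showed. Their examples also show that a power of $K$ must be lost.

We next consider arbitrary sets. Balog and Wooley \cite{BW} proved that any finite set of reals splits into a part with small additive energy and a part with small multiplicative energy. Mudgal \cite{Mu1} showed that for integers both savings can be made arbitrarily large by taking enough variables. He later obtained savings of order $\log s/\log\log s$ for the $s$-fold energies of sets of rationals \cite{Mu2}. We can keep an arbitrarily large additive saving while making the multiplicative exponent optimal.

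\begin{theorem}\label{dec}
For all $s\ge2$, $k\ge1$ and $\epsilon>0$ there is $t\in\NN$ such that every finite set $A\subseteq\CC\setminus\{0\}$ is a disjoint union $B\cup C$ with
\[ E_t(B)\le|B|^{2t-k}\quad\text{and}\quad M_s(C)\ll_{s,k,\epsilon}|C|^{s+\epsilon}. \]
Moreover, $d_s(C;n)\ll_{s,k,\epsilon}|C|^\epsilon$ for every $n$.
\end{theorem}

Finally we turn to convexity. Suppose that the first $k$ derivatives of $f$ do not vanish on an interval containing $A$. Mudgal \cite[Theorem 1.6]{Mu1} proved that if $A$ has small doubling, then $E_s(f(A))\ll|A|^{2s-k+o(1)}$, where the $o(1)$ tends to zero slowly as $s\to\infty$. The functions $\log x$ and $1/x$ satisfy this hypothesis for every $k$, and for them one expects diagonal behaviour at every $s$. Corollary \ref{fsmp} confirms this for the logarithm. For the reciprocal it is classical when $A=\{1,\dots,N\}$ (see \cite{Ka}), but for general $A$ the available saving was again that of \eqref{old}. Write $A^{-1}=\{1/a : a\in A\}$.

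\begin{theorem}\label{recip}
For all $s\ge2$ and $\epsilon>0$ there is $C>0$ such that every finite set $A\subseteq\CC\setminus\{0\}$ with $|A+A|\le K|A|$ satisfies
\[ E_s(A^{-1})\le(2K)^C|A|^{s+\epsilon}. \]
\end{theorem}

The paper is arranged as follows. In \S2 we state a geometric form of Theorem \ref{main}, give further applications and describe the method. Preliminary lemmas are collected in \S3. In \S4 we set up the decision trees on which the upper bounds rest, and state our key estimate, Proposition \ref{key}. Theorems \ref{main}, \ref{dec} and \ref{recip} are proved in \S\S5--7. We construct the extremal examples in \S8 and prove Proposition \ref{key} in \S9.

\medskip
\noindent\textbf{Notation.} The statements $X\ll_z Y$, $Y\gg_z X$ and $X=O_z(Y)$ mean that $|X|\le CY$ for a constant $C$ depending only on $z$. Logarithms are natural, $u^+=\max\{u,0\}$, and $m\cdot P=\{mx : x\in P\}$. We write $H$ for Shannon entropy and put $h(u)=-u\log u-(1-u)\log(1-u)$.

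\section{Further applications and discussion}

Our proof makes no use of the product structure of $A^s$. For $n\ne0$, let
\[ \cH_n=\{x\in\CC^s : x_1\cdots x_s=n\}. \]
We show that this hypersurface contains few points of any set with small doubling.

\begin{theorem}\label{vec}
For each $s\ge2$ there is $C_s>0$ with the following property. Let $P\subseteq\CC^s$ be finite and non-empty with $|P+P|\le K|P|$, and let $n\ne0$. Then for every integer $L\ge2$,
\begin{equation}\label{vec1}
 |P\cap\cH_n|\le|P|^{C_s/\log L}(2K)^{C_sL^2}.
\end{equation}
Moreover, with $\lambda=\log|P|/\log2K$, we have
\begin{equation}\label{vec2}
 |P\cap\cH_n|\le|P|^{C_s/\log(2+\lambda)}.
\end{equation}
\end{theorem}

Since $K$ enters polynomially, we can deduce a statement with no doubling hypothesis.

\begin{corollary}\label{iter}
For each $s\ge2$ there is $c_s>0$ such that $|mX|\ge|X|^{c_s\log\log m}$ for all $m\ge16$, all $n\ne0$ and all finite $X\subseteq\cH_n$.
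\end{corollary}

\begin{proof}
We may assume that $|X|\ge2$, so that $|mX|>m$. Put $J=\lfloor\log_2m\rfloor$ and $K=|mX|^{1/J}\ge2$. For some $0\le j<J$, the sumset $P=2^jX$ satisfies $|P+P|\le K|P|$. Apply \eqref{vec1}, with $L=\lceil J^{1/3}\rceil$, to a translate of $P$ containing $X$. This gives
\[ \log|X|\ll_s(1/\log L+L^2/J)\log|mX|\ll\log|mX|/\log\log m. \qedhere \]
\end{proof}

Taking $X=A^s\cap\cH_n$ for each $n$, we find that every finite $A\subseteq\CC\setminus\{0\}$ satisfies
\[ |A^{(s)}|\,|mA|^{s/(c_s\log\log m)}\ge|A|^s. \]
So any power saving in the size of any one product set forces unbounded growth of the iterated sumsets. This contains a qualitative form of the Bourgain--Chang theorem over $\CC$, proved without the subspace theorem or any Freiman-type theorem.

Theorem \ref{vec} applies to affine images of $P$, and hence to any equation which factors into linear forms. Here is one example.

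\begin{corollary}\label{unit}
Let $P\subseteq\RR^2$ be finite and non-empty with $|P+P|\le K|P|$, and put $\lambda=\log|P|/\log2K$. Then every circle contains at most $|P|^{C_2/\log(2+\lambda)}$ points of $P$. Hence $P$ determines at most $|P|^{1+C_2/\log(2+\lambda)}$ unit distances.
\end{corollary}

\begin{proof}
Identify $\RR^2$ with $\CC$, let $z_0$ be the centre of the circle, and apply \eqref{vec2} to the image of $P$ under $z\mapsto(z-z_0,\overline{z-z_0})$.
\end{proof}

Erd\H{o}s conjectured that $N$ points determine at most $N^{1+O(1/\log\log N)}$ unit distances. This is now known to be false in general (see \cite{ABG}). By Corollary \ref{unit}, it is true whenever $K\le\exp((\log N)^{0.99})$. Class field towers, used as in \cite{ABG,BSSZ}, also show that Theorem \ref{main} cannot be improved.

\begin{proposition}\label{sharp}
There is $c>0$ with the following property. Let $K\ge16$ and $\lambda=\log N/\log2K\ge1/c$. Then there are $A\subseteq\RR$ and $n\ne0$ such that $|A|\le N$, $|A+A|\le K|A|$ and $d_s(A;n)\ge N^{c/\log\lambda}$ for all $s\ge2$.
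\end{proposition}

Over $\RR$, the exponent of $K$ in the divisor bound of Corollary \ref{fsmp} must therefore grow exponentially with $1/\epsilon$. For integers, linear growth suffices.

\begin{theorem}\label{rat}
Let $s\ge2$ and $0<\epsilon\le1$. If $A\subseteq\ZZ$ is finite and non-empty with $|A+A|\le K|A|$, then $d_s(A;n)\ll_{s,\epsilon}K^{O_s(1/\epsilon)}|A|^\epsilon$ for every $n\ne0$.
\end{theorem}

Let us describe the method for integers. We identify a random factorisation $\bx\in P$ of $n$ by asking whether given prime powers divide given factors. Every prime factor of $n$ has to go somewhere, so we can always choose a question to which the answer is ``yes'' with probability $\gg_s1$. Now form $\bz=\by+\bmm\bx$, with $\by\in P$ and $\bmm\in\{1,\dots,L\}$ chosen at random. Since $P$ has small doubling, $\bz$ carries little information about $\bx$. However, the relevant residue of $\bz$ equals that of $\by$ if the answer is ``yes'', and it is scattered over $L$ classes if the answer is ``no'' and the prime exceeds $L$. The answer can therefore be read from $\bz$ unless that residue of $\by$ has large entropy. This cannot happen often, because the total entropy of $\by$ is $\log|P|$. Hence $\bx$ has small entropy. Over a number field we run this argument at all places at once.

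Splitting a set successively by valuations is an idea of Chang \cite{Ch2}, which P\'alv\"olgyi and Zhelezov \cite{PZ} recast in terms of queries. Zhang, Zeng and Wang \cite{ZZW} recover local data from a sum and measure the loss by conditional entropy. Those arguments start from a multiplicative hypothesis and bound the number of additive relations, whereas ours runs in the opposite direction. The reduction modulo a fixed integer in Lemma \ref{res} is in the spirit of \cite{Bu,GMT}.

Our estimates become trivial once $K$ exceeds a small power of $|A|$, so Conjecture \ref{es} remains open between its two extreme cases. We also make no progress on arbitrary convex functions.

\section{Preliminaries}

Let $P,U,V,W$ be finite, non-empty subsets of an abelian group, with $|P+P|\le K|P|$. We use the Pl\"unnecke--Ruzsa inequality and Ruzsa's triangle inequality \cite{TV}, namely
\begin{equation}\label{pr}
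 |mP-m'P|\le K^{m+m'}|P|\quad\text{and}\quad|U-W||V|\le|U-V||V-W|.
\end{equation}
They imply that a set with small doubling occupies few residue classes.

\begin{lemma}\label{res}
Let $P$ be a finite, non-empty subset of a torsion-free abelian group with $|P+P|\le K|P|$. Let $G$ be a subgroup and let $p,j\in\NN$. If the elements of $S\subseteq P\cap G$ are pairwise incongruent modulo $p^j\cdot G$, then $|S|\le K^{(p+1)j+3}$.
\end{lemma}

\begin{proof}
Let $P_0$ be a largest intersection of $P$ with a coset of $G$. Let $R\subseteq P$ contain one element of each coset that meets $P$, so that $|R||P_0|\ge|P|$. The elements $w+x-p^jy$, with $(w,x,y)\in R\times S\times P_0$, are distinct. Indeed, the class modulo $G$ determines $w$, the class modulo $p^j\cdot G$ then determines $x$, and there is no torsion. Hence $|S||P|\le|2P-p^j\cdot P|$. By \eqref{pr}, for each $i\ge1$ we have
\[ |2P-p^i\cdot P|\le|2P-p^{i-1}\cdot P|\,\frac{|P-p\cdot P|}{|P|}\le K^{p+1}|2P-p^{i-1}\cdot P|. \]
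Since $|2P-P|\le K^3|P|$, the lemma follows.
\end{proof}

For Theorem \ref{dec} we need Mudgal's many-fold version of the Balog--Szemer\'edi--Gowers theorem.

\begin{lemma}[{\cite[Lemma 4.1]{Mu1}}]\label{bsg}
Let $k\ge1$, let $m\ge k$ be an integer and let $\theta>0$. There is an integer $t>k$ such that every finite, non-empty $A\subseteq\CC$ with $E_t(A)\ge|A|^{2t-k}$ has a subset $D$ with $|D|\gg|A|^{1-\theta}$ and $|mD|\ll_m|A|^{3k}$.
\end{lemma}

The statement in \cite{Mu1} is for products of positive reals. It gives the form above because every finitely generated subgroup of $(\CC,+)$ embeds in $(\RR_{>0},\times)$.

We will always pass to a number field, by means of the following standard fact.

\begin{lemma}\label{spec}
For every finite $Z\subseteq\CC$ there are a number field $F$ and a ring homomorphism $\QQ[Z]\to F$ which is injective on $Z$.
\end{lemma}

\begin{proof}
Adjoin the inverses of all non-zero differences of elements of $Z$, and take the quotient by a maximal ideal. By the Nullstellensatz this is a number field.
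\end{proof}

Let $Z$ contain $0$ and all the numbers under consideration, including any reciprocals. Then such a map preserves cardinalities, does not enlarge sumsets, and sends solutions of our equations to solutions.

For a place $v$ of a number field $F$, let $|\cdot|_v$ be the absolute value extending the usual real or $p$-adic one on $\QQ$, and put $w_v=[F_v:\QQ_v]/[F:\QQ]$. The weights of the places above any given place of $\QQ$ sum to $1$. The product formula states that
\begin{equation}\label{pf}
 \sum_v w_v\log|a|_v=0\qquad(a\in F^\times).
\end{equation}

We use the basic properties of entropy freely, together with the elementary bounds
\begin{equation}\label{hb}
 u\log(1/u)\le h(u)\le u\log(e/u)\quad\text{and}\quad h(u)\le2\sqrt{u(1-u)}\qquad(0<u<1).
\end{equation}

Lastly, for $\xi\in F$ let $\chi_\xi$ be the corresponding character of the compact dual of the discrete group $(F,+)$. Norms are taken with respect to Haar probability measure, so that $E_s(B)=\|\sum_{\xi\in B}\chi_\xi\|_{2s}^{2s}$. The next lemma is the usual smoothness inequality for $L^{2s}$.

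\begin{lemma}\label{smooth}
Let $f$ and $g$ be finite linear combinations of the $\chi_\xi$. Suppose that no frequency of $g$ has the form $\xi_1+\dots+\xi_s-\xi_{s+1}-\dots-\xi_{2s-1}$, where the $\xi_i$ are frequencies of $f$. Then $\|f+g\|_{2s}^2\le\|f\|_{2s}^2+2s\|g\|_{2s}^2$.
\end{lemma}

\begin{proof}
We may assume that $f\ne0$. The two sets of frequencies are disjoint, so $\Phi(t)=\int|f+tg|^{2s}$ is positive for real $t$. By hypothesis $\Phi'(0)=0$, and H\"older's inequality gives $\Phi''\le2s(2s-1)\Phi^{1-1/s}\|g\|_{2s}^2$. Hence
\[ (\Phi^{1/s})''\le s^{-1}\Phi^{1/s-1}\Phi''\le4s\|g\|_{2s}^2, \]
and it remains to integrate twice.
\end{proof}

\section{Set up for the decision trees}

Throughout this section $F$ is a number field, $r\in\NN$, and $P\subseteq F^r$ is a finite set with $|P+P|\le K|P|$. We fix a non-empty set $X\subseteq P\cap(F^\times)^r$ and a parameter $0<\delta\le1/4$. We choose $\eta=\eta(\delta)\in(0,1/4)$ so small that
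\begin{equation}\label{eta}
 2\eta+\delta^{-1}\eta\bigl(7+2\log(e/2\eta)\bigr)\le1/2,
\end{equation}
and we let $L\ge\eta^{-2}$ be an integer. A place of $F$ is called \emph{small} if it is archimedean or lies above a prime $p\le L$. All other places are called \emph{large}.

Let $S\subseteq X$ be non-empty. For an index $1\le i\le r$, a place $v$ and $g>0$, put
\[ T_{i,v}(g)=|\{x\in S : |x_i|_v>g\}|/|S|. \]
We call $(i,v,g)$ a \emph{query} for $S$ if $\tau=T_{i,v}(g)$ satisfies
\begin{equation}\label{query}
 0<\tau\le1-\delta\quad\text{and}\quad T_{i,v}(\rho g)\ge(1-\eta)\tau,
\end{equation}
where $\rho=1$ if $v$ is large and $\rho=L^3\tau^{-2}$ if $v$ is small. The second condition says that, at a small place, most elements which exceed the threshold do so by a wide margin. A query splits $S$ into the non-empty sets
\[ S^-=\{x\in S : |x_i|_v\le g\}\quad\text{and}\quad S^+=\{x\in S : |x_i|_v>g\}. \]

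By a \emph{tree on $X$} we mean a rooted tree of non-empty subsets of $X$, with root $X$, in which the children of each internal node partition it into at least two parts. Some internal nodes are designated as \emph{query nodes}. Each of these comes with a query and has children $S^-$ and $S^+$, and we write $\tau_S$ for its value of $\tau$. The remaining internal nodes may be split in any way. Put $\pi(S)=|S|/|X|$.

Our key estimate says that the query nodes of any tree carry little entropy in total.

\begin{proposition}\label{key}
Let $\kappa=\max_{1\le m\le L}|P+m\cdot P|/|P|$, so that $\kappa\le K^{L+1}$. For every tree on $X$,
\[ \sum_{\text{query nodes }S}\pi(S)h(\tau_S)\le\frac{4\log|P|}{\delta\eta\log L}+2\log(L\kappa). \]
\end{proposition}

We postpone the proof to \S9, and study here the sets on which no further query can be made.

\begin{lemma}\label{tail}
Suppose that $S$ admits no query. For each $i$ and $v$, let $g_{i,v}$ be the least $g>0$ with $T_{i,v}(g)\le1-\delta$, and put $u_{i,v}(x)=\log(|x_i|_v/g_{i,v})$. Then:
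\begin{enumerate}
\item[(i)] fewer than $\delta|S|$ elements of $S$ have $u_{i,v}(x)<0$;
\item[(ii)] if $v$ is large, then $u_{i,v}\le0$ on $S$;
\item[(iii)] if $v$ is small, then the mean of $u_{i,v}^+$ over $S$ is $O_\delta(\log L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $T=T_{i,v}$. The number $g_{i,v}$ is one of the values $|x_i|_v$, and (i) follows from its minimality. If $v$ is large and $T(g_{i,v})>0$, then $(i,v,g_{i,v})$ is a query. This proves (ii).

Let $v$ be small. Define $g_0=g_{i,v}$ and $g_{j+1}=L^3(1-\eta)^{-2(j+1)}g_j$. We claim that $T(g_j)\le(1-\eta)^j$ for all $j\ge0$. Assume this for some $j$, and put $\tau=T(g_j)$. If $\tau\le(1-\eta)^{j+1}$, the next case follows by monotonicity. Otherwise $g_{j+1}\ge L^3\tau^{-2}g_j$. Since $(i,v,g_j)$ is not a query, we then have $T(g_{j+1})<(1-\eta)\tau$, and the claim follows. The mean of $u_{i,v}^+$ is therefore at most
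\[ \sum_{j\ge0}(1-\eta)^j\log(g_{j+1}/g_j)\ll_\delta\log L. \qedhere \]
\end{proof}

The product formula shows that a set on which every absolute value is nearly constant must be small.

\begin{lemma}\label{height}
Let $S\subseteq X$ be non-empty, let $D\ge1$, and put $u_{i,v}(x)=\log(|x_i|_v/g_{i,v})$ for some numbers $g_{i,v}>0$. Suppose that each $u_{i,v}$ vanishes on $S$ when $v$ is large, and that $\sum_i|u_{i,v}|$ has mean at most $D\log L$ over $S$ when $v$ is small. Then
\[ \log|S|\ll DL^2\log2K. \]
If $F=\QQ$, then also $|S|\ll_{r,D,L}1$.
\end{lemma}

\begin{proof}
The small places have total weight at most $L$. Hence the set $S'$ of $x\in S$ with
\[ \sum_{i,v}w_v|u_{i,v}(x)|\le2DL\log L \]
has at least $|S|/2$ elements. Choose a prime $p\in(L,2L]$ and put $j=\lceil4DL\rceil+1$. The places above $p$ are large, so $S$ lies in the additive group
\[ G=\{x\in F^r : |x_i|_v\le g_{i,v}\text{ for all }i\text{ and all }v\mid p\}. \]

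Suppose that $x,x'\in S'$ are congruent modulo $p^j\cdot G$ and that $x_i\ne x_i'$ for some $i$. At every place,
\[ \log|x_i-x_i'|_v\le\log|x_i|_v+|u_{i,v}(x)|+|u_{i,v}(x')|+e_v, \]
where $e_v=\log2$ if $v$ is archimedean, $e_v=-j\log p$ if $v\mid p$, and $e_v=0$ otherwise. Summing with the weights $w_v$ and applying \eqref{pf} on both sides, we get
\[ 0\le4DL\log L+\log2-j\log p, \]
which contradicts the choice of $j$. So the elements of $S'$ are pairwise incongruent modulo $p^j\cdot G$, and the first assertion follows from Lemma \ref{res}. When $F=\QQ$, the quotient $G/(p^j\cdot G)$ has $p^{jr}$ elements, which gives the second.
\end{proof}

\section{Proof of Theorem \ref{main}}

We begin with the geometric form.

\begin{proof}[Proof of Theorem \ref{vec}]
By Lemma \ref{spec} we may assume that $P\subseteq F^s$ and $n\in F^\times$ for a number field $F$. We may also assume that $X=P\cap\cH_n$ is non-empty. We use the notation of \S4 with $r=s$ and $\delta=1/(2s)$. For $L<\eta^{-2}$ the bound \eqref{vec1} is trivial if $C_s$ is large, so let $L\ge\eta^{-2}$.

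Starting from $X$, split every node which admits a query, until no such node remains. This gives a tree on $X$ all of whose internal nodes are query nodes. Let $\bx$ be uniform on $X$. Revealing the path of $\bx$ one step at a time, and then $\bx$ itself, we get from the chain rule that
\begin{equation}\label{chain}
 \log|X|=\sum_{\text{query nodes }S}\pi(S)h(\tau_S)+\sum_{\text{leaves }S}\pi(S)\log|S|.
\end{equation}

Let $S$ be a leaf, with $g_{i,v}$ and $u_{i,v}$ as in Lemma \ref{tail}, and fix a place $v$. By part (i) of that lemma, and since $s\delta<1$, some $x\in S$ has $u_{i,v}(x)\ge0$ for all $i$. But the sum
\[ \sum_{i=1}^s u_{i,v}(x)=\log|n|_v-\sum_{i=1}^s\log g_{i,v} \]
does not depend on $x\in S$. It is therefore non-negative, and so
\[ \sum_{i=1}^s|u_{i,v}(x)|\le2\sum_{i=1}^s u_{i,v}^+(x)\qquad\text{for every }x\in S. \]
Parts (ii) and (iii) of Lemma \ref{tail} now show that Lemma \ref{height} applies with $D\ll_s1$. Thus $\log|S|\ll_sL^2\log2K$. Inserting this and Proposition \ref{key} into \eqref{chain}, we obtain
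\[ \log|X|\ll_s\frac{\log|P|}{\log L}+L^2\log2K, \]
which is \eqref{vec1}.

For \eqref{vec2} we may assume that $|P|\ge2$ and $K=|P+P|/|P|$. Then $K\le|P|$, so $\lambda\ge1/2$. Take $L=\lceil(2+\lambda)^{1/3}\rceil$, and note that both $1/\log L$ and $L^2/\lambda$ are $O(1/\log(2+\lambda))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{fsmp}]
The set $P=A^s$ satisfies $|P+P|\le K^s|P|$ and $|P\cap\cH_n|=d_s(A;n)$. Since $\log|P|/\log(2K^s)\ge\log|A|/\log2K$, Theorem \ref{main} follows from \eqref{vec2}. The divisor bound in Corollary \ref{fsmp} follows from \eqref{vec1} with $L=\lceil\exp(sC_s/\epsilon)\rceil$. Finally,
\[ M_s(A)=\sum_nd_s(A;n)^2\le|A|^s\max_nd_s(A;n). \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{rat}]
Run the same argument with $F=\QQ$ and $P=A^s$. By the last assertion of Lemma \ref{height}, each leaf has $O_{s,L}(1)$ elements. Bukh \cite{Bu} proved that $|A+m\cdot A|\le K^{O(\log2m)}|A|$ for all $m\in\NN$, so $\log\kappa\ll_s\log L\log K$. Now \eqref{chain} and Proposition \ref{key} give
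\[ \log|X|\le O_s\Bigl(\frac{\log|A|}{\log L}+\log L\log K\Bigr)+O_{s,L}(1). \]
It remains to take $L=\lceil\exp(C/\epsilon)\rceil$ with $C$ large in terms of $s$.
\end{proof}

\section{Proof of Theorem \ref{dec}}

We remove structured subsets one at a time, as in \cite{BW,Mu1}. We may assume that $\epsilon\le1$. Put $\theta=\epsilon/(8s)$. Choose an integer $m\ge\max\{k,16\}$ such that
\[ 3ks/(c_s\log\log m)\le\epsilon/4, \]
where $c_s$ is the constant of Corollary \ref{iter}. Let $t$ be given by Lemma \ref{bsg}.

Set $A_0=A$. As long as $E_t(A_{j-1})>|A_{j-1}|^{2t-k}$, Lemma \ref{bsg} supplies a non-empty set $D_j\subseteq A_{j-1}$ with
\[ |D_j|\gg|A_{j-1}|^{1-\theta}\ge|A|^{-\theta}|A_{j-1}|\quad\text{and}\quad|mD_j|\ll_m|A|^{3k}, \]
and we put $A_j=A_{j-1}\setminus D_j$. Suppose that the process stops after $J$ steps. Take $B=A_J$ and $C=D_1\cup\dots\cup D_J$, so that $E_t(B)\le|B|^{2t-k}$. If $J=0$ we are done. Otherwise
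\[ J\ll|A|^\theta\log2|A|\ll_\theta|A|^{2\theta}\quad\text{and}\quad|C|\ge|D_1|\gg|A|^{1/2}. \]

Fix $n\ne0$ and indices $j_1,\dots,j_s\le J$. The set $X=(D_{j_1}\times\dots\times D_{j_s})\cap\cH_n$ satisfies $|mX|\ll_{m,s}|A|^{3ks}$, so Corollary \ref{iter} gives $|X|\ll_{m,s}|A|^{\epsilon/4}$. Summing over the indices, we conclude that
\[ d_s(C;n)\ll J^s|A|^{\epsilon/4}\ll|A|^{\epsilon/2}\ll|C|^\epsilon, \]
with constants depending on $s$, $k$ and $\epsilon$. The bound for $M_s(C)$ follows as before. \qed

\section{Proof of Theorem \ref{recip}}

By Lemma \ref{spec} we may assume that $A\subseteq F^\times$ for a number field $F$. We use the notation of \S4 with $r=1$, $P=A$ and an arbitrary non-empty $X\subseteq A$. Choose $\delta\le1/4$ so small that
\[ \gamma=2\delta+\frac{1+\log2s}{\log(1/\delta)} \]
is at most $\epsilon/(8s)$. Then choose $L\ge\eta^{-2}$ with $4/(\delta\eta\log L)\le\gamma$. Implied constants in this section depend only on $s$ and $\epsilon$.

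Queries do not separate off rare elements of small absolute value. Such elements have large reciprocals, so we can treat them with Lemma \ref{smooth} instead. Put $\theta_v=2s$ for archimedean $v$ and $\theta_v=1$ otherwise. Given $S\subseteq X$, a place $v$ and $g>0$, let $S_0$, $S_1$ and $S_2$ consist of the $a\in S$ with
\[ |a|_v\le g,\qquad g<|a|_v\le\theta_vg\qquad\text{and}\qquad|a|_v>\theta_vg \]
respectively. We call $(v,g)$ a \emph{gap} for $S$ if $\sigma=|S_0|/|S|$ lies in $(0,\delta)$ and $|S_1|\le\delta|S_0|$.

Build a tree on $X$ as follows. If a node admits a query, make it a query node. If it admits no query but has a gap, call it a gap node and split it into those of $S_0,S_1,S_2$ that are non-empty. Otherwise make it a leaf.

Let $S$ be a leaf, and write $g_v$ and $u_v$ for the quantities in Lemma \ref{tail}. Let $\sigma(g)$ be the proportion of $a\in S$ with $|a|_v\le g$, so that $\sigma(g)<\delta$ for $g<g_v$. Since $S$ has no gap, we have $\sigma(\theta_vg)\ge(1+\delta)\sigma(g)$ for all $g<g_v$. For non-archimedean $v$ this forces $u_v\ge0$ on $S$. For archimedean $v$ it gives $\sigma((2s)^{-j}g_v)\le(1+\delta)^{-j}$, so $(-u_v)^+$ has mean $O(1)$. Together with Lemma \ref{tail}, this verifies the hypotheses of Lemma \ref{height}, and hence
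\begin{equation}\label{leaf}
 \log|S|\ll\log2K.
\end{equation}

Now take any coefficients $c_a\in\CC$, and put $N(S)=\|\sum_{a\in S}c_a\chi_{1/a}\|_{2s}^2$. By the triangle inequality and Cauchy's inequality, at a leaf and at a query node we have, respectively,
\begin{equation}\label{w1}
 N(S)\le|S|\sum_{a\in S}|c_a|^2\quad\text{and}\quad N(S)\le\frac{N(S^-)}{1-\tau_S}+\frac{N(S^+)}{\tau_S}.
\end{equation}
At a gap node, each $a\in S_0$ has $|1/a|_v\ge1/g$, while any signed sum of $2s-1$ reciprocals of elements of $S_2$ has absolute value less than $1/g$ at $v$. With $\beta=\delta\sigma$, Lemma \ref{smooth} therefore gives
\begin{equation}\label{w2}
 N(S)\le\frac{N(S_1)}{\beta}+\frac{N(S_0\cup S_2)}{1-\beta}\le\frac{N(S_1)}{\beta}+\frac{N(S_2)+2sN(S_0)}{1-\beta}.
\end{equation}
Iterating these inequalities, we obtain
\begin{equation}\label{w3}
 N(X)\le\sum_{a\in X}\omega(a)|c_a|^2,
\end{equation}
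where $\omega(a)\ge1$ is the product of the factors in \eqref{w1} and \eqref{w2} along the path of $a$. These weights do not depend on the $c_a$.

We estimate the mean of $\log\omega$ over $X$. A query node contributes $\pi(S)h(\tau_S)$ and a leaf contributes $\pi(S)\log|S|$. By Proposition \ref{key} and \eqref{leaf}, these contributions total at most $\gamma\log|A|+O(\log2K)$. Since $\sigma<\delta\le1/4$, a gap node contributes at most
\[ \pi(S)\bigl(\beta\log(1/\beta)+2\beta+\sigma\log2s\bigr)\le\gamma\,\pi(S)\,\sigma\log(1/\sigma). \]
Here $\sigma\log(1/\sigma)$ is at most the entropy of the split at $S$. By the chain rule, the gap nodes thus contribute at most $\gamma\log|X|$ in all.

By Markov's inequality there is $X'\subseteq X$ with $|X'|\ge|X|/2$ on which $\omega\le(2K)^{O(1)}|A|^{4\gamma}$. Taking $c_a$ to be the indicator function of $X'$ in \eqref{w3}, we get
\[ \Bigl\|\sum_{a\in X'}\chi_{1/a}\Bigr\|_{2s}^2\le(2K)^{O(1)}|A|^{1+4\gamma}. \]
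Since $X$ was arbitrary, we can partition $A$ into $O(\log2|A|)$ sets with this property. The triangle inequality then gives
\[ E_s(A^{-1})\ll(\log2|A|)^{2s}(2K)^{O(1)}|A|^{s+\epsilon/2}, \]
and Theorem \ref{recip} follows. \qed

\section{Proof of Proposition \ref{sharp}}

We use the following case of the Golod--Shafarevich criterion (see \cite{TsV}). Let $F_0$ be a real quadratic field, and fix $t$ principal prime ideals of $F_0$. Suppose that the class group of $F_0$ has $2$-rank at least $2+2\sqrt{t+3}$. Then $F_0$ has an infinite, totally real, unramified pro-$2$ extension in which these primes split completely.

Let $t$ be large. Let $D$ be the product of the first $\lceil4\sqrt t\rceil$ primes greater than $5$, so that $\log D\ll\sqrt t\log t$. The first $2t$ odd primes $p\equiv\pm2\pmod5$ not dividing $D$ are at most $t^2$. Each of them is inert in exactly one of $\QQ(\sqrt D)$ and $\QQ(\sqrt{5D})$. So one of these fields, say $F_0$, has $t$ inert primes $p_1,\dots,p_t\le t^2$. By genus theory its class group has $2$-rank at least $4\sqrt t-2$, and the criterion applies.

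It follows that for every power of two $d\ge2$ there is a totally real field $F\subseteq\RR$ of degree $d$ in which each $p_j$ has $d/2$ prime factors. Its discriminant is $R^d$, where $1\le R\le\sqrt{20D}$. Put $W=p_1\cdots p_t\le t^{2t}$. Let $B(Y)$ be the set of integers of $F$ all of whose conjugates lie in $[-Y,Y]$. Distinct integers differ by at least $1$ in some embedding, so $|B(Y)|\le(3Y)^d$ for $Y\ge1$.

Take $A=B(WR)$, so that $|A|\le t^{3td}$. In the Minkowski embedding, $A+A$ is covered by $4^d$ cubes of side $WR$. The difference of two integers in one such cube lies in $A$. Hence $|A+A|\le4^d|A|$.

The ideal $(W)$ has $2^{td/2}$ factorisations $\mathfrak a\mathfrak b$ into integral ideals. For each of them, Minkowski's theorem provides non-zero elements
\[ x\in\mathfrak a\cap B\bigl((N\mathfrak a)^{1/d}R^{1/2}\bigr)\quad\text{and}\quad y\in\mathfrak b\cap B\bigl((N\mathfrak b)^{1/d}R^{1/2}\bigr). \]
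Then $x,y\in A$, and $z=xy/W$ lies in $B(R)$. A given pair $(x,y)$ arises from at most $R^d$ factorisations, because $(x)\mathfrak a^{-1}$ divides $(z)$ and the number of divisors of an ideal is at most its norm. So for some $z\ne0$,
\[ d_2(A;Wz)\ge2^{td/2}(3R^2)^{-d}\ge2^{td/4}. \]
Since $1\in A$, the same bound holds for $d_s(A;Wz)$ for all $s\ge2$.

Finally, let $d$ be the largest power of two with $4^d\le K$, and let $t$ be the largest integer with $t^{3td}\le N$. Then $d\asymp\log2K$ and $t\log t\asymp\lambda$. Thus $t$ is large if $c$ is small, and $td\gg\log N/\log\lambda$, as required. \qed

\section{Proof of Proposition \ref{key}}

We keep the notation of \S4. We first attach to each query a partition which plays the part of the residue classes in the sketch of \S2.

\begin{lemma}\label{cells}
Let $(i,v,g)$ be a query, with $\tau$ and $\rho$ as in \eqref{query}. There is a partition $\cQ$ of $F^r$ with the following properties, where $\cQ(y)$ denotes the cell containing $y$.
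\begin{enumerate}
\item[(a)] Let $|x_i|_v\le g$ and $1\le m\le L$. Then $\cQ(y+mx)=\cQ(y)$ for all but at most $\tau^2|P|/L$ elements $y\in P$. For every $y$, the cell $\cQ(y)$ belongs to a list of at most nine cells determined by $\cQ(y+mx)$.
\item[(b)] Let $|x_i|_v>\rho g$. Then for every $y$, the cells $\cQ(y+mx)$ with $1\le m\le L$ are distinct.
\end{enumerate}
\end{lemma}

\begin{proof}
If $v$ is non-archimedean, take the cosets of the group $\{y : |y_i|_v\le g\}$. Then (a) holds with no exceptional $y$. For $1\le m<L$ we have $|m|_v=1$ if $v$ is large and $|m|_v\ge1/L$ if $v$ is small, which gives (b).

If $v$ is archimedean, let it correspond to the embedding $\iota:F\to\CC$. Partition the points $y$ according to the square containing $\iota(y_i)$ in a grid of side $\ell=\rho g/2$. The squares have diameter less than $\rho g$, which gives (b). For a uniformly random translate of the grid, a given point lies within distance $Lg$ of a grid line with probability at most $4Lg/\ell=8\tau^2/L^2\le\tau^2/L$. Choose a translate for which this happens for at most $\tau^2|P|/L$ elements $y\in P$. Then (a) follows from $|\iota(mx_i)|\le Lg<\ell$.
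\end{proof}

Fix such a partition $\cQ_S$ for every query node $S$. Let $\bx$, $\by$ and $\bmm$ be independent and uniform on $X$, $P$ and $\{1,\dots,L\}$ respectively, and put $\bz=\by+\bmm\bx$. Let $\Lambda$ be the leaf containing $\bx$. Since $X\subseteq P$, the variable $\bz$ takes at most $L\kappa|P|$ values. Also $H(\bz\mid\Lambda)\ge H(\bz\mid\bx,\bmm)=\log|P|$. Therefore
\begin{equation}\label{info}
 H(\Lambda)-H(\Lambda\mid\bz)=H(\bz)-H(\bz\mid\Lambda)\le\log(L\kappa).
\end{equation}
We will bound the left side from below by reconstructing $\Lambda$ from $\bz$.

For each node $S$ define a list of cells $c_S(y)$ recursively. At the root it is empty. If $S$ is a query node, put $c_{S^-}(y)=(c_S(y),\cQ_S(y))$. Every other child inherits the list of its parent. For a query node $S$, let
\[ b_S=H\bigl(\cQ_S(\by)\mid c_S(\by)\bigr). \]
For a fixed leaf $S'$, the sum of $b_S$ over the query nodes $S$ with $S'\subseteq S^-$ equals $H(c_{S'}(\by))$, which is at most $\log|P|$. Average this over the leaves with the weights $\pi(S')$. Since $\pi(S^-)\ge\delta\pi(S)$, we obtain
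\begin{equation}\label{budget}
 \sum_{\text{query nodes }S}\pi(S)b_S\le\delta^{-1}\log|P|.
\end{equation}

For an internal node $S$, let $\xi_S$ denote the child of $S$ containing $\bx$, defined on the event $\bx\in S$. For a query node, put
\[ \Delta_S=H\bigl(\xi_S\mid\bz,\,c_S(\by),\,\bx\in S\bigr)+H\bigl(\cQ_S(\by)\mid\bz,\,\bx\in S^-\bigr). \]
This bounds the cost of taking one step down the tree and updating the list, once $\bz$ is known.

\begin{lemma}\label{local}
For every query node $S$, we have $\Delta_S\le\frac12h(\tau_S)+2b_S/(\eta\log L)$.
\end{lemma}

\begin{proof}
Write $\tau=\tau_S$ and $\cQ=\cQ_S$. Conditioning on $\bx\in S$ or on $\bx\in S^-$ leaves $\bx$, $\by$ and $\bmm$ independent. By Lemma \ref{cells}(a), Fano's inequality and \eqref{hb}, the second term of $\Delta_S$ is at most
\begin{equation}\label{fano}
 h(\tau^2/L)+(\tau^2/L)\log9\le5\tau L^{-1/2}\le5\eta\tau.
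\end{equation}

For the first term, all probabilities are conditioned on $\bx\in S$. Given the value of $c_S(\by)$, call a cell \emph{popular} if it contains $\by$ with conditional probability at least $L^{-1/2}$. There are at most $L^{1/2}$ popular cells. By Markov's inequality, $\cQ(\by)$ is unpopular with probability at most $2b_S/\log L$. Let $E$ be the event that $\cQ(\bz)$ is popular. It is determined by $\bz$ and $c_S(\by)$, and we use it to guess that $\bx\in S^-$. The two error probabilities are
\[ \alpha=\Pr(E\text{ holds and }\bx\in S^+)\quad\text{and}\quad\beta=\Pr(E\text{ fails and }\bx\in S^-). \]

If $|x_i|_v>\rho g$, then by Lemma \ref{cells}(b), for each fixed $y$ at most $L^{1/2}$ values of $m$ make $\cQ(y+mx)$ popular. By \eqref{query}, the other elements of $S^+$ have probability at most $\eta\tau$. This bounds $\alpha$, while Lemma \ref{cells}(a) bounds $\beta$:
\[ \alpha\le\eta\tau+\tau L^{-1/2}\le2\eta\tau\quad\text{and}\quad\beta\le\frac{\tau^2}{L}+\frac{2b_S}{\log L}\le\eta^2\tau+\frac{2b_S}{\log L}. \]
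Put $q=\Pr(E)$. The first term of $\Delta_S$ is at most the entropy of $\xi_S$ given the indicator of $E$, which equals
\[ q\,h\Bigl(\frac{\alpha}{q}\Bigr)+(1-q)\,h\Bigl(\frac{\beta}{1-q}\Bigr), \]
where a term with zero weight is omitted. By concavity, the first summand is at most $h(\alpha)\le h(2\eta\tau)$. Since $1-q-\beta\le\tau$, by \eqref{hb} the second is at most $2\sqrt{\beta\tau}\le\eta\tau+\beta/\eta$. Combining these estimates with \eqref{fano}, we find that
\[ \Delta_S\le h(2\eta\tau)+7\eta\tau+\frac{2b_S}{\eta\log L}. \]

By \eqref{hb} we have $h(2\eta\tau)\le2\eta h(\tau)+2\eta\tau\log(e/2\eta)$. Also $\log(1/\tau)\ge1-\tau\ge\delta$, so $\tau\le h(\tau)/\delta$. The lemma now follows from \eqref{eta}.
\end{proof}

Let $S_j$ be the node at depth $j$ containing $\bx$, with $S_j=\Lambda$ once the leaf has been reached. Put $\Omega_j=(S_j,c_{S_j}(\by))$, so that $\Omega_0$ is constant. The chain rule gives
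\[ H(\Lambda\mid\bz)\le\sum_{j\ge0}H(\Omega_{j+1}\mid\Omega_j,\bz). \]
On the event $S_j=S$, the variable $\Omega_{j+1}$ is obtained from $\Omega_j$ by revealing $\xi_S$ and then, if $S$ is a query node and $\xi_S=S^-$, the cell $\cQ_S(\by)$. So a query node contributes at most $\pi(S)\Delta_S$ to this sum. Any other internal node contributes at most $\pi(S)H(\xi_S\mid\bx\in S)$. On the other hand,
\[ H(\Lambda)=\sum_{\text{internal nodes }S}\pi(S)H(\xi_S\mid\bx\in S), \]
and $H(\xi_S\mid\bx\in S)=h(\tau_S)$ at a query node. Subtracting, and then using Lemma \ref{local} and \eqref{budget}, we conclude that
\begin{align*}
 H(\Lambda)-H(\Lambda\mid\bz)&\ge\sum_{\text{query nodes }S}\pi(S)\bigl(h(\tau_S)-\Delta_S\bigr)\\
 &\ge\frac12\sum_{\text{query nodes }S}\pi(S)h(\tau_S)-\frac{2\log|P|}{\delta\eta\log L}.
\end{align*}
Comparing this with \eqref{info} proves Proposition \ref{key}. \qed

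\begin{thebibliography}{99}

\bibitem{ABG} N. Alon, T. F. Bloom, W. T. Gowers, D. Litt, W. Sawin, A. Shankar, J. Tsimerman, V. Wang, M. M. Wood, \emph{Remarks on the disproof of the unit distance conjecture}, preprint, 2026.

\bibitem{BW} A. Balog, T. D. Wooley, \emph{A low-energy decomposition theorem}, Q. J. Math. \textbf{68} (2017), 207--226.

\bibitem{BSSZ} T. F. Bloom, W. Sawin, C. Schildkraut, D. Zhelezov, \emph{The sum-product conjecture is false for real numbers}, arXiv:2605.28781.

\bibitem{BC} J. Bourgain, M.-C. Chang, \emph{On the size of $k$-fold sum and product sets of integers}, J. Amer. Math. Soc. \textbf{17} (2004), 473--497.

\bibitem{BHR} P. J. Bradshaw, B. Hanson, M. Rudnev, \emph{Higher convexity and iterated second moment estimates}, arXiv:2104.11330.

\bibitem{Bu} B. Bukh, \emph{Sums of dilates}, Combin. Probab. Comput. \textbf{17} (2008), 627--639.

\bibitem{Ch1} M.-C. Chang, \emph{Factorization in generalized arithmetic progressions and applications to the Erd\H{o}s--Szemer\'edi sum-product problems}, Geom. Funct. Anal. \textbf{13} (2003), 720--736.

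\bibitem{Ch2} M.-C. Chang, \emph{The Erd\H{o}s--Szemer\'edi problem on sum set and product set}, Ann. of Math. (2) \textbf{157} (2003), 939--957.

\bibitem{ER} G. Elekes, I. Z. Ruzsa, \emph{Few sums, many products}, Studia Sci. Math. Hungar. \textbf{40} (2003), 301--308.

\bibitem{ES} P. Erd\H{o}s, E. Szemer\'edi, \emph{On sums and products of integers}, Studies in pure mathematics, Birkh\"auser, Basel, 1983, 213--218.

\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners, T. Tao, \emph{On a conjecture of Marton}, Ann. of Math. (2) \textbf{201} (2025), 515--549.

\bibitem{GMT} B. Green, F. Manners, T. Tao, \emph{Sumsets and entropy revisited}, Random Structures Algorithms \textbf{66} (2025).

\bibitem{HRR} B. Hanson, O. Roche-Newton, M. Rudnev, \emph{Higher convexity and iterated sum sets}, Combinatorica \textbf{42} (2022), 71--85.

\bibitem{Ka} A. A. Karatsuba, \emph{Analogues of Kloosterman sums}, Izv. Math. \textbf{59} (1995), 971--981.

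\bibitem{Mu1} A. Mudgal, \emph{Energy estimates in sum-product and convexity problems}, arXiv preprint, September 2021.

\bibitem{Mu2} A. Mudgal, \emph{Unbounded expansion of polynomials and products}, arXiv:2303.15910.

\bibitem{Mu3} A. Mudgal, \emph{An Elekes--R\'onyai theorem for sets with few products}, arXiv:2308.04191.

\bibitem{PZ} D. P\'alv\"olgyi, D. Zhelezov, \emph{Query complexity and the polynomial Freiman--Ruzsa conjecture}, Adv. Math. \textbf{392} (2021), 108043.

\bibitem{RS} O. Roche-Newton, I. D. Shkredov, \emph{If $A+A$ is small then $AAA$ is superquadratic}, J. Number Theory \textbf{201} (2019), 124--134.

\bibitem{So} J. Solymosi, \emph{Bounding multiplicative energy by the sumset}, Adv. Math. \textbf{222} (2009), 402--408.

\bibitem{TV} T. Tao, V. H. Vu, \emph{Additive combinatorics}, Cambridge University Press, Cambridge, 2006.

\bibitem{TsV} M. A. Tsfasman, S. G. Vl\u{a}du\c{t}, \emph{Infinite global fields and the generalized Brauer--Siegel theorem}, Mosc. Math. J. \textbf{2} (2002), 329--402.

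\bibitem{ZZW} K. Zhang, Y. Zeng, Y. Wang, \emph{Near-quadratic sum-product estimates in fixed number fields}, arXiv:2610.36930.

\end{thebibliography}

\end{document}
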